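\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\MV}{\mu_{\mathrm{MV}}}
\newcommand{\Per}{\overline{\mathrm{Per}}}
\newcommand{\Erg}{\overline{\mathrm{Erg}}}
\newcommand{\Hrel}{H^1_{\mathrm{rel}}}
\newcommand{\hol}{\mathrm{hol}}
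\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Limits of horocycle ergodic measures]{On Limits of Horocycle Ergodic Measures in All Strata of Abelian Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the $\SL$-invariant probability measures on $\HH(2)$ that are weak-$*$ limits of horocycle ergodic measures. They are the convex combinations, with arbitrary weight, of the Masur--Veech measure and the measure on one arbitrary Teichm\"uller curve. In every stratum of genus at least two, the analogous combinations are limits of periodic horocycles for every orbit closure not contained in a certain finite union of proper ones. The Eierlegende Wollmilchsau and the Ornithorynque are the only Teichm\"uller curves that receive mass $0$ or $1$ from every limit of ergodic measures.
\end{abstract}

\maketitle

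\section{Introduction}

\subsection{Context and main results}
The group $G=\SL$ acts on strata of abelian differentials. By the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, this action and its restriction to the upper triangular group $P$ are as rigid as their homogeneous models. The horocycle flow $U=\{u_s\}$ is not. Chaika, Smillie and Weiss \cite{CSW} found fractal orbit closures for it. Chaika, Khalil and Smillie \cite{CKS} found periodic horocycles in $\HH(2)$ whose measures converge to a non-ergodic $G$-invariant measure. Their limit combines the Masur--Veech measure with the measure on the Teichm\"uller curve of the regular octagon, with an unspecified weight between $1/100$ and $99/100$. This article asks which combinations occur, and in which strata.

Throughout, $\HH$ is the set of unit area surfaces in a connected component of a stratum of genus at least two, without marked points. A \emph{locus} is a $G$-orbit closure $\NN\subseteq\HH$. We write $\mu_\NN$ for the $G$-ergodic probability measure with support $\NN$, and $\MV=\mu_\HH$. Let $\Erg(\NN)$ be the weak-$*$ closure of the set of $U$-ergodic probability measures on $\NN$. Let $\Per(\NN)\subseteq\Erg(\NN)$ be the closure of the set of uniform measures on periodic $U$-orbits. We put $[\mu,\mu']=\{\theta\mu+(1-\theta)\mu':0\le\theta\le1\}$.

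In $\HH(2)$ the answer is complete.

\begin{thm}\label{thm:H2}
Let $\HH=\HH_1(2)$ and let $\nu$ be a $G$-invariant probability measure on $\HH$. The following are equivalent:
\begin{enumerate}
\item $\nu\in\Per(\HH)$;
\item $\nu\in\Erg(\HH)$;
\item $\nu\in[\mu_\VV,\MV]$ for some Teichm\"uller curve $\VV$.
\end{enumerate}
\end{thm}

The existence part holds in every stratum.

\begin{thm}\label{thm:strata}
For every $\HH$ there is a finite union $\ZZ$ of proper loci, empty in genus two, such that $[\mu_\NN,\MV]\subseteq\Per(\HH)$ for every locus $\NN\not\subseteq\ZZ$.
\end{thm}

Teichm\"uller curves are dense in $\HH$, so infinitely many of them lie outside $\ZZ$. This gives points with many different limiting distributions.

\begin{cor}\label{cor:nongen}
For $y$ in a dense $\mathrm{G}_\delta$ subset of $\HH$, every measure in $\bigcup_{\NN\not\subseteq\ZZ}[\mu_\NN,\MV]$ is an accumulation point of $\frac1T\int_0^T\delta_{u_sy}\,ds$ as $T\to\infty$. In particular, no such $y$ is generic for any measure.
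\end{cor}

These results come from a criterion for pairs of loci $\NN\subseteq\MM$. Let $p$ be the projection from relative to absolute cohomology. We say that $\MM$ \emph{expands along} $\NN$ if the Kontsevich--Zorich (KZ) cocycle on $p(T\MM)/p(T\NN)$ has a positive Lyapunov exponent with respect to $\mu_\NN$. If $\MM$ crosses itself along $\NN$, we ask this of one branch; see Section~\ref{sec:bundles}.

\begin{thm}\label{thm:main}
Suppose that $\MM$ expands along $\NN$, and that no locus $\MM'$ with $\NN\subseteq\MM'\subsetneq\MM$ does. Then $[\mu_\NN,\mu_\MM]\subseteq\Per(\MM)$.
\end{thm}

\subsection{Comparison with homogeneous dynamics}
For unipotent flows on homogeneous spaces, Mozes and Shah \cite{MS} showed that a probability measure which is a limit of ergodic measures is homogeneous. Two traces of this rigidity survive in strata. The first is a zero-one law for a few special loci. Recall that the \emph{rank} of $\NN$ is $\frac12\dim p(T\NN)$, and that the rank is \emph{full} if it equals the genus.

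\begin{thm}\label{thm:dichotomy}
Let $\NN\subsetneq\HH$ be a locus.
\begin{enumerate}
\item If $\NN$ has full rank, or is the Teichm\"uller curve of the Eierlegende Wollmilchsau or of the Ornithorynque, then $\nu(\NN)\in\{0,1\}$ for all $\nu\in\Erg(\HH)$.
\item If $\HH$ expands along $\NN$, then for every $\theta\in[0,1]$ there is a $G$-invariant probability measure $\nu\in\Per(\HH)$ with $\nu(\NN)=\theta$. This applies to every locus of rank one other than the two curves in \textup{(1)}.
\end{enumerate}
\end{thm}

The two cases cover all Teichm\"uller curves. They also cover all proper loci in genus at most three, by \cite{ABN}, and all but finitely many loci in each stratum, by \cite[Theorem 1.5]{EFW}.

\begin{rem}
The set $\ZZ$ cannot be removed from Theorem~\ref{thm:strata}. Suppose that $\NN$ is contained in a hyperelliptic locus properly contained in $\HH$. That locus has full rank, so no interior point of $[\mu_\NN,\MV]$ belongs to $\Erg(\HH)$.
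\end{rem}

The second trace is an exclusion principle.

\begin{thm}\label{thm:exclusion}
Let $\nu\in\Erg(\HH)$ give positive mass to a Teichm\"uller curve $\VV$. Then $\nu(\NN)=0$ for every locus $\NN$ not containing $\VV$. In particular, $\nu$ charges no other Teichm\"uller curve.
\end{thm}

\subsection{Comparison with earlier work}
The plan of the proof of Theorem~\ref{thm:main} comes from \cite{CKS}. One moves a periodic horocycle off $\NN$, keeping it periodic, and pushes it by the geodesic flow. The part on which the KZ cocycle is small stays near $\NN$ and the rest escapes. Forni's theorem \cite{F2} then gives $G$-invariance. The concluding remarks of \cite{CKS} suggest that this plan should work in other strata.

The difficulty is to show that the norm of the cocycle does not concentrate. In \cite{CKS} this is done by a matching argument based on explicit pseudo-Anosov maps of the octagon. Related oscillation results are due to Al-Saqban \cite{Al}. Al-Saqban and Forni \cite{AF} proved a central limit theorem, with positive variance under a simplicity hypothesis. We argue differently and need no simplicity. Concentration would produce a $U$-invariant measure on the Hodge bundle, and this would force the kernel $|s-s'|^{2\lambda}$ to have finite rank for a Lyapunov exponent $\lambda\in(0,1)$. The rank of a boundary kernel plays a similar role in Labourie's work on cross ratios \cite{La}.

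We rely on the theorem of Bonatti, Eskin and Wilkinson \cite{BEW} about projective bundles. Chaika and Khalil \cite{CK} also use such bundles, to study twists of Veech surfaces. Our zero-one laws adapt the linearization method of Dani and Margulis \cite{DM}. For rigidity of the horocycle flow inside loci of rank one, see \cite{BSW,CWY}.

\subsection{Outline of the article}
Section~\ref{sec:background} fixes notation and states the results we quote. Section~\ref{sec:avoid} shows that expanding horocycles do not return to a locus they have left. Section~\ref{sec:sufficient} reduces Theorem~\ref{thm:main} to Theorem~\ref{thm:osc}, which is proved in Section~\ref{sec:osc}. Section~\ref{sec:obstructions} contains the zero-one laws and the proof of Theorem~\ref{thm:exclusion}. The remaining statements are deduced in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

We write
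\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\hat u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},
\]
and $|\cdot|$ for Lebesgue measure. The \emph{law} of a function of $s\in[0,1]$ is the image of Lebesgue measure under it.

\subsection{Loci and flat bundles}\label{sec:bundles}
Let $S$ be the model surface and $\Sigma$ its set of zeros. By \cite{EM,EMM}, there are countably many loci, and every $G$-ergodic probability measure is some $\mu_\NN$. In a period chart, the cone over $\NN$ is a finite union of subspaces $L\otimes\C$ with $L\subseteq H^1(S,\Sigma;\R)$. We call them \emph{sheets}. The measure $\mu_\NN$ is in the Lebesgue class on the sheets. By the Mautner phenomenon it is ergodic for $U$ and for $g_t$.

To remove orbifold points and self-crossings, let $\widehat\HH$ be the finite cover of $\HH$ defined by the kernel of the action of the mapping class group on $H^1(S,\Sigma;\Z/3\Z)$. Let $\tN$ be a connected component of the manifold of pairs consisting of a point of $\widehat\HH$ above $\NN$ and a sheet through it. The map $\pi:\tN\to\NN$ is proper, onto and $G$-equivariant. The measure $\mu_\NN$ lifts to an ergodic probability measure $\mu$ on $\tN$.

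Over $\tN$ we have flat real bundles $T\NN\subseteq\Hrel$ and the projection $p:\Hrel\to H^1$. The monodromy on $\ker p$ is trivial. An integer matrix congruent to the identity modulo $3$ is neat, so it generates a group with connected Zariski closure. Hence \emph{a subspace with finite orbit under the monodromy is invariant}.

Let $\MM$ be any locus. Suppose that a sheet of $\MM$ through $y\in\tN$ contains the sheet of $\NN$. It then continues along every path in $\tN$ and has finite orbit under the monodromy. It therefore defines a flat subbundle $L\supseteq T\NN$, which we call a \emph{branch of $\MM$ along $\NN$}. In this case $\NN\subseteq\MM$. Let $X_\MM\subseteq\tN$ be the set of points lying on a sheet of $\MM$ that does not contain the sheet of $\NN$. It is closed and $\mu$-null.

The bundle $p(T\NN)$ is symplectic, and $H^1$ is a semisimple flat bundle \cite{AEM}. The precise meaning of ``$\MM$ expands along $\NN$'' is that $p(L)\cap p(T\NN)^\perp$ has a positive exponent for some branch $L$. Here $\perp$ denotes the symplectic complement.

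\subsection{The KZ cocycle and the sup norm}
The group $G$ acts on the flat bundles by parallel transport along orbits. This action is the KZ cocycle, and we write it as $v\mapsto gv$. On $\Hrel$ we use the continuous norm $\norm{v}_y=\sup_\gamma|v(\gamma)|/|\hol_y(\gamma)|$ of \cite{AGY}, where $\gamma$ runs over saddle connections. On $H^1$ we use the quotient norm. Both satisfy
\begin{equation}\label{eq:norm}
e^{-|t|}\norm v\le\norm{g_tv}\le e^{|t|}\norm v .
\end{equation}

For $\xi=(\xi_1,\xi_2)\in\Hrel\otimes\R^2$ based at $y$, let $y+\xi$ be the endpoint of the straight path in period coordinates that starts at $y$ with velocity $\xi$. It is defined on an open neighborhood of the zero section, and $G$ maps straight paths to straight paths. We identify a real class $v$ with $(v,0)$, so that
\begin{equation}\label{eq:equiv}
g_tu_s(y+v)=g_tu_sy+e^t\,g_tu_sv .
\end{equation}
If $pv\in p(T\NN)^\perp$, then $y+v$ has area one.

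\begin{thm}\label{thm:KZ}
Let $W\subseteq p(T\NN)^\perp$ be an irreducible flat bundle over $\tN$ with top Lyapunov exponent $\lambda>0$.
\begin{enumerate}
\item The only measurable $G$-invariant subbundles of $W$ are $0$ and $W$ \cite[Theorem 1.1]{EFW}.
\item We have $\lambda<1$ \cite{F1}, and $W$ is not isotropic \cite[Appendix A]{EM}.
\item Every $P$-invariant probability measure on $\mathbb P(W)$ that projects to $\mu$ is carried by the Oseledets subspace of $\lambda$ \cite[Theorem 1.3]{BEW}.
\end{enumerate}
\end{thm}

\subsection{Equidistribution and recurrence}

\begin{thm}[{\cite[Theorem 2.10]{EMM}, \cite[Theorem 1.1]{F2}}]\label{thm:push}
Let $\rho$ be a $U$-invariant probability measure on $\NN$ that gives no mass to any smaller locus. Then $(g_t)_*\rho\to\mu_\NN$ as $t\to\infty$ outside a set of density zero. The same holds on $\tN$, with limit $\mu$.
\end{thm}

The statement on $\tN$ follows in the same way as the one on $\NN$. Indeed, a limit of the time averages is $P$-invariant and projects to $\mu_\NN$, so it equals $\mu$ by ergodicity.

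\begin{thm}[{\cite[Theorem 6.3]{MW}}]\label{thm:MW}
For all $l,\e>0$ there is a compact set $K\subset\HH$ with the following property. If every saddle connection of $y$ has length at least $l$ at some point of $u_{[0,T]}y$, then $|\{s\in[0,T]:u_sy\in K\}|\ge(1-\e)T$.
\end{thm}

The hypothesis holds for all $T$ when $y$ lies in a given compact set and $l$ is small. It also holds for large $T$ when $y$ has no horizontal saddle connection shorter than $l$. So $K$ has mass at least $1-\e$ for every $U$-invariant probability measure carried by surfaces of the second kind.

\section{Avoidance of loci}\label{sec:avoid}

\begin{prop}\label{prop:avoid}
Let $\NN\subsetneq\HH$ be a locus and let $\e>0$. There is a compact set $\Omega\subset\HH\setminus\NN$ such that for every compact $K\subset\HH\setminus\NN$ there is $R\geq0$ with the following properties.
\begin{enumerate}
\item For $y\in K$ and $t\ge R$, we have $|\{\sigma\in[-1,1]:g_tu_\sigma y\notin\Omega\}|\le\e$.
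\item For $y\in\HH$ and $t\ge R$, we have
\[
\big|\{s\in[0,1]: g_tu_sy\notin\Omega\ \text{ and }\ g_ru_sy\in K\text{ for some }r\in[0,t-R]\}\big|\le3\e .
\]
\end{enumerate}
If $\Omega$ is allowed to depend on $K$, one can take $R=0$.
\end{prop}

\begin{proof}
By \cite[Proposition 2.13]{EMM}, there is a function $f:\HH\to[1,\infty]$ with the following properties. It is bounded on compact subsets of $\HH\setminus\NN$, and its sublevel sets are relatively compact in $\HH\setminus\NN$. It changes by a bounded factor under bounded elements of $G$. Finally, there is $b_0$ such that for every $c>0$, all large $t$ and all $y$, the average of $f$ over $g_t\mathrm{SO}(2)y$ is at most $cf(y)+b_0$.

Write $u_\sigma=q_\sigma k_\sigma$, with $q_\sigma$ lower triangular and $k_\sigma$ the rotation by $-\arctan\sigma$. The elements $g_tq_\sigma g_{-t}$ are bounded for $t\ge0$ and $|\sigma|\le1$. Taking $c=1/\sup_Kf$, we find $C$ independent of $K$, and $R$ depending on $K$, such that
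\[
\int_{-1}^1f(g_tu_\sigma y)\,d\sigma\le C\qquad(y\in K,\ t\ge R).
\]
Markov's inequality gives (1), with $\Omega$ the closure of $\{f\le C/\e\}$.

For (2), consider the compact set of $s\in[0,1]$ for which $g_ru_sy\in K$ for some $r\in[0,t-R]$. Attach to each such $s$ the open interval with center $s$ and radius $e^{-2r}$. Since
\[
g_tu_{s+e^{-2r}\sigma}\,y=g_{t-r}u_\sigma(g_ru_sy),
\]
at most a proportion $\e/2$ of this interval is sent outside $\Omega$. Choose a finite subcover of multiplicity at most two. It lies in $[-1,2]$, so its total length is at most $6$. This gives (2).

For the last claim, add the compact set $g_{[0,R]}u_{[-1,1]}K$ to $\Omega$.
\end{proof}

\section{A sufficient condition}\label{sec:sufficient}

In this section we deduce Theorem~\ref{thm:main} from the following statement.

\begin{thm}\label{thm:osc}
Let $W$ be as in Theorem~\ref{thm:KZ}. The complement of the zero section in $W$ carries no nonzero finite $U$-invariant measure whose projection to $\tN$ is absolutely continuous with respect to $\mu$.
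\end{thm}

Let $\NN\subseteq\MM$ be as in Theorem~\ref{thm:main}. Since $\Per(\MM)$ is closed, it suffices to treat a weight $\theta\in(0,1)$, which we now fix. By semisimplicity, we can choose a branch $L$ of $\MM$ and an irreducible flat bundle $W\subseteq p(L)\cap p(T\NN)^\perp$ with top exponent $\lambda>0$. Put $E=L\cap p^{-1}(W)$. The minimality of $\MM$ and the irreducibility of $W$ give
\begin{equation}\label{eq:minimal}
W\cap p(L')=0\quad\text{for every branch $L'$ along $\NN$ of a locus $\MM'\subsetneq\MM$.}
\end{equation}

\subsection{Outline of the proof}
We displace a periodic horocycle of $\NN$ by a small vector in $E$ and push it by $g_t$. We tune the size of the vector so that, at time $t$, the displacement is still small on a proportion $\theta$ of the horocycle. By Theorem~\ref{thm:osc}, most of the other points moved away long before time $t$. We also arrange that they did so over a compact set, and transversally to the proper subloci of $\MM$. Proposition~\ref{prop:avoid} then keeps them away from those subloci.

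\subsection{A periodic horocycle and its deformation}

\begin{lem}\label{lem:periodic}
There are $x\in\tN$ and $v\in E_x$ such that $G\pi(x)$ is dense in $\NN$, $pv\ne0$, $u_1x=x$ and $u_1v=v$.
\end{lem}

\begin{proof}
By \cite{SW}, $\tN$ contains a horizontally periodic surface. In a period chart around it, the smaller loci meet the sheet of $\NN$ in countably many subspaces $L_i\otimes\C$ with $L_i\subsetneq T\NN$. Perturb the real part of the periods within $T\NN$ so that it lies in no $L_i$. Horizontal saddle connections stay horizontal, so the surface remains horizontally periodic.

Let its cylinders have core curves $\gamma_i$, circumferences $c_i$ and vector of moduli $\mathbf m$. Let $\gamma_i^*\in H^1(S,\Sigma;\R)$ be the class dual to $\gamma_i$, and let $\mathcal R$ be the smallest rational subspace containing $\mathbf m$. The closure of the $U$-orbit is the torus of twists with direction $\mathcal R$. Hence $\sum t_ic_i\gamma_i^*\in T\NN$ for all $\mathbf t\in\mathcal R$; see \cite[Section 3]{Wr}. Adding this class to the imaginary part of the periods replaces $\mathbf m$ by $\mathbf m+\mathbf t$ and does not change the real part. Choose $\mathbf t$ small with $\mathbf m+\mathbf t$ rational, and rescale to area one. The resulting point $x$ has a periodic $U$-orbit and lies in no smaller locus.

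After applying some $g_t$, we may assume that $u_1x=x$ and that the monodromy of this loop is a multitwist
\[
\Delta v=v\pm\sum n_i\,v(\gamma_i)\,\gamma_i^*,\qquad n_i>0 .
\]
This map is unipotent and preserves $W_x$, so it fixes a nonzero $w\in W_x$. Then $0=\langle\Delta w-w,w\rangle=\pm\sum n_iw(\gamma_i)^2$, so $w$ vanishes on every $\gamma_i$. Any $v\in L_x$ with $pv=w$ also vanishes on every $\gamma_i$, and is therefore fixed by $\Delta$.
\end{proof}

By \eqref{eq:equiv}, for all small $a$ the point $x+av$ is a unit area surface in $\MM$ fixed by $u_1$.

\subsection{Growth of the displacement}
Let $\mathbb S$ be the unit sphere bundle of $E$, with the induced action of $G$. For $s\in[0,1]$ and $r\ge0$, put
\[
z(s,r)=\frac{g_ru_sv}{\norm{g_ru_sv}}\in\mathbb S,\qquad \ell(s,r)=r+\log\norm{g_ru_sv}.
\]
By \eqref{eq:norm}, $\ell(s,\cdot)$ is nondecreasing and $2$-Lipschitz. Scale $v$ so that $\ell(s,0)\le0$ for all $s$. Define the quantile
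\[
b(t)=\min\big\{\beta:|\{s:\ell(s,t)\le\beta\}|\ge\theta\big\}.
\]
It is also $2$-Lipschitz, and $b(0)\le0$.

The law $m_r$ of $z(\cdot,r)$ is $U$-invariant. By Theorem~\ref{thm:push}, there are $T_i\to\infty$ such that $\frac1{T_i}\int_0^{T_i}m_r\,dr$ converges to a $P$-invariant probability measure $m$ projecting to $\mu$.

\begin{lem}\label{lem:growth}
We have $m(\ker p)=0$, and $b(T_i)\ge T_i$ for all large $i$.
\end{lem}

\begin{proof}
The function $\varphi(z)=\log\norm{g_1z}$ is bounded and continuous on $\mathbb S$. Uniformly in $s$,
\begin{equation}\label{eq:telescope}
\int_0^T\varphi(z(s,r))\,dr=\log\norm{g_Tu_sv}+O(1).
\end{equation}
The same identity holds in $\mathbb P(W)$, with $pv$ in place of $v$. There, Theorem~\ref{thm:KZ}(3) applies to every limit of the averaged laws, so
\[
\frac1{T_i}\int_0^1\log\norm{g_{T_i}u_s\,pv}\,ds\longrightarrow\lambda .
\]
The map $p$ does not increase norms, so $\int\varphi\,dm\ge\lambda$.

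By Birkhoff's theorem, $\chi(z)=\lim\frac1t\log\norm{g_tz}$ exists $m$-almost everywhere, and $\int\chi\,dm=\int\varphi\,dm$. The exponents of $E$ are those of $W$ together with zeros coming from $\ker p$, so $\chi\le\lambda$. Hence $\chi=\lambda$ almost everywhere. Since $\chi=0$ on $\ker p$, the first claim follows.

Let $I_i=\{s:\ell(s,T_i)\le b(T_i)\}$, so that $|I_i|\ge\theta$. Any limit of the normalized laws of $z$ on $I_i\times[0,T_i]$ is a $g_t$-invariant probability measure bounded by $m/\theta$. The integral of $\varphi$ against it is therefore $\lambda$. By \eqref{eq:telescope}, the mean of $\ell(\cdot,T_i)$ over $I_i$ is $(1+\lambda+o(1))T_i$. This mean is at most $b(T_i)$.
\end{proof}

\subsection{Choice of times and levels}
List the proper subloci of $\MM$ as $\NN_1,\NN_2,\dots$, allowing repetitions. The list includes $\NN$. By Lemma~\ref{lem:growth}, there are compact sets $C_k\subset\mathbb S$, disjoint from $\ker p$ and from the fibers over $X_{\NN_1}\cup\dots\cup X_{\NN_k}$, with
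\[
m(\operatorname{int}C_k)>1-4^{-k}/10 .
\]

Let $\xi\in C_k$ be based at $y$, and let $j\le k$. Every sheet of $\NN_j$ through $y$ belongs to a branch $L'$ along $\NN$, and $\xi\notin L'$ by \eqref{eq:minimal}. So $y+\eta\xi\notin\NN_j$ for small $\eta>0$, locally uniformly in $(y,\xi)$. By compactness, we can fix $\eta_k\in(0,1/k)$ such that
\begin{equation}\label{eq:Kk}
K_k=\{y+\eta_k\xi:(y,\xi)\in C_k\}\quad\text{is a compact subset of }\ \HH\setminus(\NN_1\cup\dots\cup\NN_k).
\end{equation}
We also require that $x+av$ be defined and lie in $\MM$ for $|a|\le\eta_k$.

For $\beta>0$, let $\tau(s,\beta)\in(0,\infty]$ be the first time $r$ at which $\ell(s,r)=\beta$.

\begin{lem}\label{lem:choice}
There are $t_n\to\infty$, with $b_n:=b(t_n)>0$, such that the projections of $m_{t_n}$ to $\tN$ converge to $\mu$, and such that for all $k\le n$:
\begin{enumerate}
\item $m_{t_n}(C_k)\ge1-2^{-k}$;
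\item $|\{s:\tau(s,b_n)\le t_n\text{ and }z(s,\tau(s,b_n))\notin C_k\}|\le2^{-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $n$ and take $T=T_i$ large. For $k\le n$, the set
\[
B_k=\{(s,r)\in[0,1]\times[0,T]:z(s,r)\notin C_k\}
\]
has area at most $4^{-k}T/10$.

Call $t\in[0,T]$ a \emph{bad time} in any of three cases: $m_t(C_k)<1-2^{-k}$ for some $k\le n$; or $t<n$; or the projection of $m_t$ is more than $1/n$ from $\mu$ in a fixed metric for the weak-$*$ topology. By Markov's inequality, the first case occurs on a set of measure at most $T/10$. By Theorem~\ref{thm:push}, so do the other two together. Since $b$ is $2$-Lipschitz, the image of the bad times under $b$ has measure at most $4T/10$.

Next fix $s$. The levels $\beta$ with $(s,\tau(s,\beta))\in B_k$ lie in the image of the $s$-slice of $B_k$ under $\ell(s,\cdot)$. So the set of such pairs $(s,\beta)$ has area at most $2\cdot4^{-k}T/10$. Call $\beta$ a \emph{bad level} if, for some $k\le n$, the corresponding set of $s$ has measure greater than $2^{-k}$. The bad levels have measure at most $2T/10$.

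Choose $\beta\in(0,T)$ that is neither a bad level nor the image of a bad time. Since $b(0)\le0$ and $b(T)\ge T$, there is $t_n\in[0,T]$ with $b(t_n)=\beta$. These times have the required properties.
\end{proof}

\begin{lem}\label{lem:spread}
For every $R>0$, we have $|\{s:|\ell(s,t_n)-b_n|\le R\}|\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
Let $\rho_n$ be the law of
\[
s\longmapsto e^{t_n-b_n}g_{t_n}u_s\,pv=e^{\ell(s,t_n)-b_n}\,p\big(z(s,t_n)\big)\in W .
\]
It is $U$-invariant because $u_1v=v$. Suppose the lemma fails. Then for some $k$, the measure in the statement exceeds $2^{1-k}$ for infinitely many $n$. By Lemma~\ref{lem:choice}(1), for these $n\ge k$ the measure $\rho_n$ gives mass at least $2^{-k}$ to the compact set $\{e^cp(z):|c|\le R,\ z\in C_k\}$, which misses the zero section. A weak-$*$ limit on the complement of the zero section is then nonzero, finite and $U$-invariant, and its projection is at most $\mu$. This contradicts Theorem~\ref{thm:osc}.
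\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:osc}}
Let $\Omega_{i,j}$ be the set given by Proposition~\ref{prop:avoid} for $\NN_j$ and $\e=1/i$. By \eqref{eq:Kk}, there is $R_k>0$ for which that proposition holds with $K=K_k$ and all $i,j\le k$. Using Lemma~\ref{lem:spread}, choose $n=n(k)\ge k$ with
\begin{equation}\label{eq:gap}
|\{s:|\ell(s,t_n)-b_n|\le2R_k\}|\le2^{-k}.
\end{equation}
Put $y_k=x+\eta_ke^{-b_n}v$, and let $\nu_k$ be the law of $g_{t_n}u_sy_k$. This is the uniform measure on a periodic horocycle in $\MM$. By \eqref{eq:equiv},
\begin{equation}\label{eq:orbit}
g_ru_sy_k=g_ru_sx+\eta_k\,e^{\ell(s,r)-b_n}\,z(s,r).
\end{equation}

Let $A_k=\{s:\ell(s,t_n)<b_n\}$. The definition of $b$ and \eqref{eq:gap} give $\theta-2^{-k}\le|A_k|\le\theta$. Write $\nu_k=\nu_k'+\nu_k''$, where the two terms come from $A_k$ and from its complement. After passing to a subsequence, they converge to measures $\nu'$ and $\nu''$.

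For $s\in A_k$, the displacement in \eqref{eq:orbit} at time $t_n$ has norm at most $\eta_k$, which tends to $0$. The laws of the base points converge to the probability measure $\mu$. Hence $\nu'$ has mass $\theta$ and $\nu'\le\mu_\NN$.

For $s\notin A_k$, the time $\tau=\tau(s,b_n)$ is at most $t_n$. By Lemma~\ref{lem:choice}(2) and \eqref{eq:gap}, all such $s$ outside a set of measure $2^{1-k}$ satisfy
\[
z(s,\tau)\in C_k\qquad\text{and}\qquad\ell(s,t_n)>b_n+2R_k .
\]
The first condition and \eqref{eq:orbit} give $g_\tau u_sy_k\in K_k$. The second gives $\tau\le t_n-R_k$. By Proposition~\ref{prop:avoid}(2),
\[
\nu_k''(\HH\setminus\Omega_{i,j})\le3/i+2^{1-k}\qquad(k\ge i,j).
\]
Hence $\nu''$ has mass $1-\theta$, and $\nu''(\NN_j)=0$ for every $j$.

The measure $\nu=\nu'+\nu''$ belongs to $\Per(\MM)$, so it is $U$-invariant. Its restrictions to $\NN$ and to the complement of $\NN$ are $\nu'$ and $\nu''$, so both are $U$-invariant. By ergodicity, $\nu'=\theta\mu_\NN$. Theorem~\ref{thm:push}, applied on $\MM$ to $\nu''/(1-\theta)$, shows that along a sequence of times
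\[
(g_t)_*\nu\longrightarrow\theta\mu_\NN+(1-\theta)\mu_\MM .
\]
Since $\Per(\MM)$ is closed and invariant under $g_t$, the proof is complete. \qed

\section{Oscillations of the KZ cocycle}\label{sec:osc}

We now prove Theorem~\ref{thm:osc}. Suppose that $\rho$ is a measure of the forbidden kind. By ergodicity, we may normalize it so that it projects to $\mu$. Its conditional probability measures on the fibers then satisfy $u_*\rho_y=\rho_{uy}$ for $u\in U$. In this section, each identity involving a fixed element of $G$ is asserted for $\mu$-almost every $y$.

\subsection{An equivariant tensor}

\begin{lem}\label{lem:Q}
There is a measurable section $Q$ of $\operatorname{Sym}^2W$, almost everywhere nonzero and positive semidefinite, such that
\begin{equation}\label{eq:Q}
Q(u_sy)=u_sQ(y),\qquad Q(g_ty)=e^{-2\lambda t}g_tQ(y).
\end{equation}
\end{lem}

\begin{proof}
Let $V_y\neq0$ be the span of the support of $\rho_y$. Let $c_y$ be the infimum of $\rho_y(f\ne0)$ over nonzero $f\in V_y^*$. It is positive, by lower semicontinuity and compactness of the unit sphere. The set
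\[
D_y=\Big\{f\in V_y^*:\int\min(|f|,1)\,d\rho_y\le c_y/2\Big\}
\]
is a closed neighborhood of $0$, and it is bounded by Fatou's lemma. The average of $f\otimes f$ over $D_y$ is therefore an inner product on $V_y$. Let $Q_0(y)=\sum e_i\otimes e_i$, where $(e_i)$ is an orthonormal basis. The construction uses only the linear structure, so $Q_0$ is $U$-equivariant.

Let $\mathcal Q$ be the space of $U$-equivariant measurable sections of $\operatorname{Sym}^2W$, modulo null sets. Given finitely many such sections, the space of linear relations among their values at $y$ is a $U$-invariant function of $y$. It is constant by ergodicity, so $\mathcal Q$ is finite dimensional.

The formula $(g_t\cdot Q)(y)=g_tQ(g_{-t}y)$ defines a continuous linear flow on $\mathcal Q$. It preserves the cone of positive semidefinite sections, which is closed, convex, nonzero and contains no line. By Brouwer's theorem, each $g_{1/n!}$ fixes a ray of this cone. An accumulation point of these rays is fixed by the whole flow. So there are $\kappa\in\R$ and a nonzero $Q$ in the cone with $g_tQ(y)=e^{2\kappa t}Q(g_ty)$. By ergodicity, $Q(y)\neq0$ almost everywhere.

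Project the centered Gaussian measure with covariance $Q(y)$ to $\mathbb P(W_y)$, and integrate over $\mu$. The result is a $P$-invariant measure on $\mathbb P(W)$. By Theorem~\ref{thm:KZ}(3), the range of $Q(y)$ lies in the Oseledets subspace of $\lambda$. Hence $\norm{g_nQ(y)}=e^{(2\lambda+o(1))n}$. By recurrence, $\log\norm{Q(g_ny)}$ is bounded along a subsequence. Therefore $\kappa=\lambda$.
\end{proof}

\subsection{A kernel on the group}
Define a symmetric bilinear form on $\operatorname{Sym}^2W$ by $(e\otimes e,f\otimes f)=\langle e,f\rangle^2$, where $\langle\cdot,\cdot\rangle$ is the symplectic form. It is $G$-invariant. Two positive semidefinite tensors pair to zero exactly when their ranges are symplectically orthogonal. For $h\in G$, put
\[
Q_y(h)=h^{-1}Q(hy)\in\operatorname{Sym}^2W_y,\qquad F_h(y)=\big(Q(y),Q_y(h)\big).
\]

\begin{lem}\label{lem:kernel}
There is $c\ne0$ such that $F_h=c\,|h_{21}|^{2\lambda}$ almost everywhere, for every $h\in G$ with lower left entry $h_{21}\neq0$.
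\end{lem}

\begin{proof}
Let $J$ be the rotation by $\pi/2$, so that $Jg_t=g_{-t}J$. By \eqref{eq:Q},
\[
Q(g_ty)=e^{-2\lambda t}g_tQ(y),\qquad J^{-1}Q(Jg_ty)=e^{2\lambda t}g_tJ^{-1}Q(Jy).
\]
So $F_J$ is $g_t$-invariant, and equals a constant $c$. By symmetry of the form, $F_{J^{-1}}(y)=F_J(J^{-1}y)=c$ as well. If $h_{21}\ne0$, write $h=ug_tJ^{\pm1}u'$ with $u,u'\in U$ and $e^{-t}=|h_{21}|$. Then \eqref{eq:Q} gives
\[
F_h(y)=e^{-2\lambda t}F_{J^{\pm1}}(u'y)=c\,|h_{21}|^{2\lambda}.
\]

It remains to show that $c\neq0$. By invariance of the form,
\begin{equation}\label{eq:pair}
\big(Q_y(h),Q_y(h')\big)=F_{h'h^{-1}}(hy).
\end{equation}
Let $W'_y$ be the smallest subspace of $W_y$ that contains the range of $Q_y(h)$ for almost every $h\in G$. Since $Q_{gy}(h)=gQ_y(hg)$, this is a nonzero measurable $G$-invariant subbundle. By Theorem~\ref{thm:KZ}(1), $W'=W$. If $c=0$, then \eqref{eq:pair} and Fubini's theorem show that $W'$ is isotropic. This contradicts Theorem~\ref{thm:KZ}(2).
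\end{proof}

\subsection{Proof of Theorem~\ref{thm:osc}}
By Lemma~\ref{lem:kernel}, \eqref{eq:pair} and Fubini's theorem, there is a point $y$ such that
\[
\big(Q_y(\hat u_s),Q_y(\hat u_{s'})\big)=c\,|s-s'|^{2\lambda}\qquad\text{for almost every }(s,s')\in\R^2 .
\]
The left side is a bilinear form on the fixed finite dimensional space $\operatorname{Sym}^2W_y$. So, for almost every $s'$, the functions $s\mapsto|s-s'|^{2\lambda}$ all lie in one finite dimensional space, modulo null sets. But $0<2\lambda<2$, so $|s-s'|^{2\lambda}$ fails to be $C^2$ exactly at $s=s'$. These functions are therefore linearly independent, a contradiction. \qed

\section{Zero-one laws}\label{sec:obstructions}

\subsection{Linearization}
We use the method of \cite{DM} in the following form.

\begin{lem}\label{lem:linear}
Let $D$ be a standard Borel $U$-space, $\Phi:D\to\HH$ an equivariant Borel map, and $T:D\to(0,\infty)$ an invariant Borel function. Let $O',K'\subseteq D$ be Borel sets such that $\Phi$ is at most $q$-to-one on $K'$. Suppose that every $z\in O'$ satisfies
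\[
|\{s\in[0,T(z)]:u_sz\in K'\}|\ge T(z)/2,\qquad|\{s\in\R:u_sz\in O'\}|\le\kappa T(z).
\]
Then $\rho(\Phi(O'))\le2\kappa q$ for every $U$-invariant probability measure $\rho$ on $\HH$.
\end{lem}

\begin{proof}
By monotone convergence, we may assume that $T\le T_0$ on $O'$. Fix $y\in\HH$ and $T_1>0$. Consider the points $z\in\Phi^{-1}(y)$ whose orbit meets $O'$ during $[0,T_1]$. Each spends time at least $T(z)/2$ in $K'$ during $[0,T_1+T_0]$, and these times add up to at most $q(T_1+T_0)$. Each spends total time at most $\kappa T(z)$ in $O'$. Hence
\[
|\{s\in[0,T_1]:u_sy\in\Phi(O')\}|\le2\kappa q(T_1+T_0).
\]
Integrate over $y$, divide by $T_1$, and let $T_1\to\infty$.
\end{proof}

\subsection{Loci with isometric normal bundle}

\begin{prop}\label{prop:isometric}
Suppose that $\Hrel=T\NN\oplus B$ over $\tN$, where $B$ is a flat bundle with a parallel Euclidean norm $|\cdot|$. Then $\nu(\NN)\in\{0,1\}$ for every $\nu\in\Erg(\HH)$.
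\end{prop}

\begin{proof}
For $\xi\in B_y\otimes\R^2$, let $\Phi(y,\xi)$ be the surface $y+\xi$ rescaled to area one, whenever it is defined. The group $U$ acts on these pairs, transporting $\xi$ and sending it to $(\xi_1+s\xi_2,\xi_2)$. The map $\Phi$ is equivariant. Near the zero section, it lifts to a local homeomorphism into $\widehat\HH$. For $Y\subseteq\tN$, write $Y_\delta=\{(y,\xi):y\in Y,\ |\xi|<\delta\}$.

Let $\nu_n\to\nu$ be ergodic, and suppose that $\nu(\NN)>0$. Choose a relatively compact open set $O\subset\tN$ and $c>0$ with $\nu(\pi(O))>c$. By Theorem~\ref{thm:MW}, there is a compact set $K\supseteq O$ in $\tN$ in which every forward $U$-orbit segment starting in $O$ spends at least half its time. By compactness, there are $\eta>0$ and $q$ such that $\Phi$ is defined and at most $q$-to-one on $K_\eta$, and open on $O_\eta$.

Let $\delta<\eta/2$. Apply Lemma~\ref{lem:linear} on the invariant set $\{\xi_2\ne0\}$, with
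\[
O'=O_\delta,\qquad K'=K_\eta,\qquad T=\frac{\eta}{2|\xi_2|},\qquad\kappa=\frac{4\delta}\eta .
\]
It gives $\nu_n(\Phi(O_\delta\cap\{\xi_2\ne0\}))\le8q\delta/\eta$, which is less than $c$ for small $\delta$. On the other hand, $\Phi(O_\delta)$ is an open set containing $\pi(O)$, so its $\nu_n$-mass exceeds $c$ for large $n$. Thus $\nu_n$ has a generic point $\Phi(y,\xi)$ with $y\in O$, $|\xi|<\delta$ and $\xi_2=0$. The norm of $\xi$ is constant along this orbit.

Given $\e>0$, Theorem~\ref{thm:MW} provides a compact set $Y\subset\tN$, depending only on $O$ and $\e$, in which the orbit of $y$ spends a proportion at least $1-\e$ of its time. For small $\delta$, the compact set $\Phi(\overline{Y_\delta})$ therefore has $\nu_n$-mass at least $1-\e$ for large $n$. So it also has $\nu$-mass at least $1-\e$. Letting $\delta\to0$ gives $\nu(\NN)\ge1-\e$.
\end{proof}

\subsection{Periodic horocycles}

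\begin{prop}\label{prop:periodic}
If $\mathcal C$ is a periodic horocycle and $\nu\in\Erg(\HH)$, then $\nu(\mathcal C)\in\{0,1\}$.
\end{prop}

\begin{proof}
The surfaces in $\mathcal C$ are horizontally periodic \cite{V}, say with $k$ cylinders. Let $d_0$ record the heights of the cylinders and the lengths $l_1,\dots,l_e$ of the horizontal saddle connections. Let $\Theta(d,\tau)$ be the unit area surface with the same cylinder diagram, data $d$ and twists $\tau\in\mathbb T^k$. The map $\Theta$ is continuous, and $\Theta(d_0,\cdot)$ is finite-to-one. It carries a linear flow on each torus $\{d\}\times\mathbb T^k$ to the horocycle flow.

Fix a compact neighborhood $O$ of $\mathcal C$, and let $\delta\in(0,1)$. Every surface close enough to $\mathcal C$ is of one of two kinds. Either it equals $\Theta(d,\tau)$ with $|d-d_0|<\delta$, or it has a non-horizontal saddle connection with holonomy within $\delta$ of some $(l_i,0)$.

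To bound the mass of the second kind, let $D$ be the space of pairs $(y,\gamma)$, where $\gamma$ is a non-horizontal saddle connection of $y$. Put $T=1/|\operatorname{Im}\hol_y(\gamma)|$. Let $O'$ consist of the pairs with $y\in O$ and holonomy within $\delta$ of some $(l_i,0)$. Let $K'$ consist of the pairs with $y\in K$ and $|\hol_y(\gamma)|\le\max l_i+2$, where $K$ is given by Theorem~\ref{thm:MW} for $O$ and $\e=1/2$. Lemma~\ref{lem:linear} applies with $\kappa=2e\delta$ and with $q$ independent of $\delta$. So the surfaces of the second kind in $O$ have mass $O(\delta)$, uniformly over invariant probability measures.

Now let $\nu_n\to\nu$ be ergodic, with $\nu(\mathcal C)>0$. By the above, for large $n$ the measure $\nu_n$ has a generic point $\Theta(d_n,\tau_n)$, and we can take $d_n\to d_0$. So $\nu_n$ is the image of Haar measure on a coset of a subtorus $S_n\subseteq\mathbb T^k$. Along a subsequence, the annihilators of the $S_n$, which are primitive subgroups of $\Z^k$, converge pointwise to a primitive subgroup. Comparing Fourier coefficients shows that $\nu$ is the image under $\Theta(d_0,\cdot)$ of Haar measure on a coset of a subtorus.

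The preimage of $\mathcal C$ in $\mathbb T^k$ is a finite union of linear circles, and one of them has positive measure in this coset. The coset is therefore contained in that circle, and $\nu(\mathcal C)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exclusion}}
Let $\nu_n\to\nu$ be ergodic. Since $\VV$ is a single orbit, it is disjoint from $\NN$. The length $l_n\in(0,\infty]$ of the shortest horizontal saddle connection is $\nu_n$-almost everywhere constant. After passing to a subsequence, we are in one of two cases.

\emph{Case 1: $l_n=\infty$ for all $n$.} By Theorem~\ref{thm:MW}, there is a compact set $K$ with $(g_{-k})_*\nu_n(K)\ge1/2$ for all $k$ and $n$. Write $K=K_\VV\cup K_\NN$, where the two pieces are compact and disjoint from $\VV$ and $\NN$ respectively. Given $\e>0$, let $\Omega_\VV$ and $\Omega_\NN$ be the corresponding sets of Proposition~\ref{prop:avoid}, with $R=0$.

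By Fatou's lemma, each $\nu_n$ has a generic point $y$ with $g_{-k}y\in K$ for infinitely many $k\ge1$. One of the two pieces contains infinitely many of these points. Since
\[
u_{[0,e^{2k}]}\,y=g_ku_{[0,1]}(g_{-k}y),
\]
Proposition~\ref{prop:avoid}(1) shows that $\nu_n(\Omega_\VV)\ge1-\e$ or $\nu_n(\Omega_\NN)\ge1-\e$. In the limit, $\min(\nu(\VV),\nu(\NN))\le\e$. As $\e$ is arbitrary, $\nu(\NN)=0$.

\emph{Case 2: $l_n<\infty$ for all $n$.} Since $\nu\ne0$, we have $l:=\inf l_n>0$. Put $r_n=\log(l_n/l)\ge0$ and $\nu_n'=(g_{-r_n})_*\nu_n$. These measures are ergodic, and their shortest horizontal saddle connections have length $l$. By Theorem~\ref{thm:MW}, a subsequence converges to a probability measure $\nu'$. We claim that
\begin{equation}\label{eq:monotone}
\nu(\mathcal Y)\le\nu'(\mathcal Y)\qquad\text{for every proper locus }\mathcal Y .
\end{equation}
Indeed, choose a compact set $K\subset\HH\setminus\mathcal Y$ with $\nu'(\operatorname{int}K)>1-\nu'(\mathcal Y)-\e$. Let $\Omega$ be given by Proposition~\ref{prop:avoid} with $R=0$. The $U$-invariance of $\nu_n'$ gives $\nu_n(\Omega)\ge(1-\e)\nu_n'(K)$. Hence $\nu(\mathcal Y)\le\nu'(\mathcal Y)+2\e$, which proves the claim.

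In particular, $\nu'(\VV)>0$. The measure $\nu'$ is carried by the closed set of surfaces that have a chain of horizontal saddle connections of total length $l$. Write $\VV=Gx_0$. If $gx_0$ is such a surface, then $g$ maps one of the countably many periods of $x_0$ to $(l,0)$, and this determines $Ug$. So these surfaces form countably many horocycles in $\VV$, all periodic by the Veech dichotomy \cite{V}. One of them has positive $\nu'$-mass, and hence full mass by Proposition~\ref{prop:periodic}. Thus $\nu'(\NN)=0$, and \eqref{eq:monotone} gives $\nu(\NN)=0$. \qed

\section{Proofs of the remaining results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
For (1), we verify the hypothesis of Proposition~\ref{prop:isometric}. If $\NN$ has full rank, take for $B$ a constant complement of $T\NN\cap\ker p$ in $\ker p$. For the two exceptional curves, take for $B$ the preimage under $p$ of $p(T\NN)^\perp$. Matheus and Yoccoz \cite{MY} showed that the affine group acts on this space through a finite group.

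For (2), choose a minimal locus $\MM$ that expands along $\NN$. Then $\MM\ne\NN$, and Theorem~\ref{thm:main} provides the measure $\theta\mu_\NN+(1-\theta)\mu_\MM$.

Finally, suppose that $\NN$ has rank one and $\HH$ does not expand along it. Then all KZ exponents of $\NN$ other than $\pm1$ vanish. By Aulicino \cite{Au}, a locus with this property is a Teichm\"uller curve. By M\"oller \cite{Mo} and Aulicino--Norton \cite{AN}, it is one of the two exceptional curves.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Let $\ZZ$ be the union of the proper loci of rank at least two, together with the exceptional curve if $\HH$ contains one. This union is finite by \cite[Theorem 1.5]{EFW}, and it is empty in genus two by \cite{Mc}.

Let $\NN\not\subseteq\ZZ$ be a proper locus. It has rank one and is not exceptional, so $\HH$ expands along it. Any locus that expands along $\NN$ has rank at least two and is not contained in $\ZZ$, so it equals $\HH$. Theorem~\ref{thm:main} therefore applies with $\MM=\HH$. The case $\NN=\HH$ follows, since $\MV$ is an endpoint of these segments.
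\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H2}]
Theorem~\ref{thm:strata} shows that (3) implies (1), and (1) clearly implies (2). By \cite{Mc}, every $G$-invariant probability measure on $\HH_1(2)$ is a countable convex combination of $\MV$ and measures on Teichm\"uller curves. If it lies in $\Erg(\HH)$, then at most one curve appears, by Theorem~\ref{thm:exclusion}. So (2) implies (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nongen}]
We use the Baire category argument of \cite{CKS}. Let $\nu=\theta\mu_\NN+(1-\theta)\MV$, with $\NN\not\subseteq\ZZ$ and $\theta\in[0,1)$ rational. For $k\ge1$, consider the set of $y$ for which $\frac1T\int_0^T\delta_{u_sy}\,ds$ is at distance less than $1/k$ from $\nu$ for some $T>k$. This set is open. It contains all but finitely many members of a sequence of periodic horocycles whose measures converge to $\nu$. Since $\nu$ has full support, the set is dense. Now intersect over the countably many triples $(\NN,\theta,k)$, and recall that the set of accumulation points of the orbit averages is closed.
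\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:dichotomy} leaves one kind of locus undecided: those whose rank is neither one nor full, and whose exponents on $p(T\NN)^\perp$ all vanish. Apisa \cite{Ap} has confined loci with this vanishing property to an explicit list. To apply Proposition~\ref{prop:isometric} to such a locus, one would also need to control the monodromy on relative cohomology.

Outside $\HH(2)$, we have not described all $G$-invariant elements of $\Erg(\HH)$. In $\HH(1,1)$, Theorem~\ref{thm:strata} produces every segment $[\mu_\NN,\MV]$, and Theorem~\ref{thm:exclusion} rules out many other measures. Neither theorem settles the following.

\begin{ques}
Can a limit of ergodic measures on $\HH(1,1)$ charge two different eigenform loci? Can it charge both a Teichm\"uller curve and the rest of an eigenform locus containing that curve?
\end{ques}

\end{document}
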